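\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.5cm]{geometry}

\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{thmi}{Theorem}
\newtheorem{cori}{Corollary}
\newtheorem*{ques}{Question}

\newcommand{\ZZ}{\mathbf Z}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\FF}{\mathbf F}
\newcommand{\PP}{\mathbf P}
\newcommand{\Ocal}{\mathcal O}
\newcommand{\Sscr}{\mathscr S}
\newcommand{\Yscr}{\mathscr Y}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PSp}{PSp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Vect}{Vect}

\title{Fundamental groups and Picard groups of strata of Siegel varieties}
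\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the \'etale fundamental groups of closed strata in the moduli space of principally polarized abelian varieties of dimension $g\geq 3$ in characteristic $p$. For every closed Ekedahl--Oort stratum of dimension at least two, the fundamental group is the prime-to-$p$ congruence group. For $g\geq 4$, the same is shown for the supersingular locus and for all closed Newton strata of $p$-rank zero. In particular, the images of these strata in the coarse moduli space are simply connected. We also prove that the Picard group has rank one for the $p$-rank zero locus when $g\geq 4$, and for the supersingular locus when $g\geq 6$. There is no restriction on $p$.
\end{abstract}

\maketitle

\section*{Introduction}

This paper studies the global topology of closed strata in Siegel modular varieties modulo $p$. We consider two invariants of such a stratum:
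\begin{enumerate}
\item its category of finite \'etale covers, including those of degree divisible by $p$;
\item its group of line bundles.
\end{enumerate}
Closed strata are usually singular, may have many irreducible components, and can have very large codimension. We show that, above an explicit threshold, both invariants nevertheless come from the ambient variety (the second one up to $p$-power torsion).

Let $k$ be an algebraic closure of $\FF_p$. Fix $g\geq 3$ and an integer $N\geq 3$ prime to $p$. Let $S$ be a connected component of the moduli space over $k$ of principally polarized abelian varieties of dimension $g$ with full level $N$ structure. Write $\Sigma\subset V_0\subset S$ for the supersingular locus and the $p$-rank zero locus.

\subsection*{Fundamental groups of strata}
Put $\widehat\ZZ^p=\prod_{\ell\neq p}\ZZ_\ell$ and
\[
\Gamma^p:=\ker\bigl(\Sp_{2g}(\widehat\ZZ^p)\to \Sp_{2g}(\ZZ/N)\bigr).
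\]
If $Z\subset S$ is a connected subvariety, the prime-to-$p$ Tate module of the universal abelian scheme defines a monodromy representation
\[
\rho_Z:\pi_1(Z)\longrightarrow\Gamma^p .
\]
The image of $\rho_Z$ is well understood. Indeed, $\rho_Z$ is surjective exactly when $Z$ remains connected at all prime-to-$p$ levels. Connectedness and irreducibility theorems for strata were proved by Oort \cite{Oort-strat}, Ekedahl--van der Geer \cite{EvdG}, Chai \cite{Chai} and Chai--Oort \cite{ChaiOort}; see Wedhorn--Ziegler \cite{WZ} for Shimura varieties of Hodge type. These results concern covers obtained from level structures, and leave open whether a stratum has other covers.

\begin{ques}
For which closed strata $Z\subset S$ is $\rho_Z$ injective?
\end{ques}

The closest computation known to us is for $g=2$. There the supersingular locus is a configuration of rational curves, whose pro-\'etale fundamental group was studied by van den Hove \cite{vdH}. That group is free, and $\rho_\Sigma$ is not injective. Our main result is that the situation in higher dimension is the opposite one.

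\begin{thmi}[Th.~\ref{th-main}]\label{th-intro-pi1}
Let $Z\subset S$ be a closed subset of one of the following kinds:
\begin{enumerate}
\item $Z$ is a union of Ekedahl--Oort strata and $\dim Z\geq 2$.
\item $Z$ is a union of Newton strata, $\Sigma\subset Z\subset V_0$ and $g\geq 4$.
\end{enumerate}
Then $Z$ is connected and $\rho_Z:\pi_1(Z)\to\Gamma^p$ is an isomorphism.
\end{thmi}

Thus every connected finite \'etale cover of $Z$ extends to $S$ and is dominated by a cover of prime-to-$p$ level. Case (1) includes all closed $p$-rank strata, and case (2) includes the supersingular locus. Neither of the bounds $\dim Z\geq 2$ and $g\geq 4$ can be lowered (\S\ref{sec-counter}). We do not treat those closed Newton strata of positive $p$-rank which are not unions of Ekedahl--Oort strata.

\begin{cori}[Cor.~\ref{cor-coarse}]
For $Z$ as in Th.~\ref{th-intro-pi1}, the image of $Z$ in the coarse moduli space of principally polarized abelian varieties is simply connected.
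\end{cori}

\subsection*{Picard groups of complete strata}
Let $\omega$ denote the Hodge line bundle.

\begin{thmi}[Th.~\ref{th-pic}]\label{th-intro-pic}
Let $Z\subset V_0$ be a closed subset of one of the following kinds:
\begin{enumerate}
\item $Z$ is a union of Ekedahl--Oort strata containing all those of dimension $\leq 3$, and $g\geq 4$.
\item $Z$ is a union of Newton strata containing $\Sigma$, and $g\geq 6$.
\end{enumerate}
Then restriction induces an isomorphism $\Pic(S)[1/p]\simeq\Pic(Z)[1/p]$, and $\Pic(Z)\otimes\QQ=\QQ\,\omega$.
\end{thmi}

For example, when $g\geq 6$, a morphism from the supersingular locus to a projective variety is either constant or finite (Cor.~\ref{cor-finite}).

\subsection*{Skeleta and leaves}
Let $Y_d$ be the union of the Ekedahl--Oort strata of dimension $\leq d$. We compare both $S$ and $Z$ with $Y_2$, or with $Y_3$ in the case of Picard groups. Descending to a small skeleton by means of the ampleness of $\omega$ is the method used for connectedness in \cite{Oort-strat} and \cite{EvdG}.

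For $S$, we use that $Y_d$ is a set-theoretic complete intersection in the minimal compactification when $d<g$. This is implicit in the regular sequences of Hasse invariants of Boxer \cite{Boxer} and Goldring--Koskivirta \cite{GK}, and it allows us to apply Grothendieck's Lefschetz theory.

For Newton strata, the difficulty is that the intersection of $Z$ with an Ekedahl--Oort stratum $E$ need not be smooth, and that a cover of $Z$ is not known in advance to extend to $S$. We extend the cover of $Z\cap E$ to an affine scheme \'etale over $E$, and apply Artin vanishing along the central leaves in the \emph{complement} of $Z$. The use of the affineness of leaves to bound cohomological degrees is familiar from the work of Caraiani--Scholze \cite{CS}. Here we need only its local form, which follows from Vasiu's purity theorem \cite{Vasiu}.

\subsection*{Outline}
\S\ref{sec-review} collects the facts on strata, Hasse invariants and leaves that we use. In \S\ref{sec-ci}, we compare $S$ with its skeleta. The vanishing theorem along leaves is the subject of \S\ref{sec-vanishing}. Th.~\ref{th-intro-pi1} is proved in \S\ref{sec-pi1}, and Th.~\ref{th-intro-pic} in \S\ref{sec-pic}.

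\section{Review of stratifications}\label{sec-review}

Locally closed subsets carry their reduced structure unless stated otherwise. Cohomology with finite or $\ell$-adic coefficients is \'etale cohomology. We write $\Lambda=\ZZ/\ell^a$, where $\ell\neq p$ is any prime and $a\geq 1$.

\subsection{Siegel varieties}\label{sec-siegel}
We refer to \cite[Chaps.~IV, V]{FC}. The variety $S$ is smooth and irreducible of dimension $n=g(g+1)/2$. It is the special fiber of a smooth scheme $\Sscr$ over the Witt ring $W=W(k)$, which has geometrically connected fibers and carries a universal abelian scheme $A$.

The minimal compactification $\Sscr^*$ is flat and projective over $W$, and $\omega$ extends to an ample line bundle on it. Its geometric fibers are irreducible, with boundary of codimension $g$. Write $S^*$ for its special fiber and $\partial=S^*\setminus S$. The scheme $\Sscr$ also admits a smooth proper toroidal compactification, whose boundary is a relative divisor with normal crossings.

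\subsection{Ekedahl--Oort strata and Hasse invariants}\label{sec-EO}
Two points $x,y\in S(k)$ lie in the same Ekedahl--Oort (EO) stratum when $A_x[p]\simeq A_y[p]$. By \cite{Oort-strat}, the strata $E_\varphi$ are indexed by the integer sequences $(\varphi(1),\dots,\varphi(g))$ with $\varphi(i)-\varphi(i-1)\in\{0,1\}$, where $\varphi(0)=0$. They have the following properties (see also \cite[Cor.~8.4]{EvdG} for smoothness).
\begin{enumerate}
\item $E_\varphi$ is smooth of pure dimension $\sum_i\varphi(i)$.
\item The closure of $E_\varphi$ is a union of strata, and it contains $E_\psi$ whenever $\psi(i)\leq\varphi(i)$ for all $i$.
\item The $p$-rank on $E_\varphi$ is positive if and only if $\varphi(1)=1$. The $p$-rank zero locus $V_0$ is complete.
\end{enumerate}

The \emph{$d$-skeleton} $Y_d\subset S$ is the union of the strata of dimension $\leq d$. It is closed, and each stratum of dimension $d$ is open in it. We note two consequences of (1)--(3).

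\begin{lemma}\label{lem-small}\
\begin{enumerate}
\item One has $Y_{g-1}\subset V_0$.
\item A closed union of EO strata whose dimension is at least $2$ contains $Y_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\varphi(1)=1$, then $\varphi(i)\geq 1$ for all $i$, so $\dim E_\varphi\geq g$. This proves (1).

The sequences of sum $\leq 2$ are $(0,\dots,0)$, $(0,\dots,0,1)$ and $(0,\dots,0,1,1)$. If $\varphi$ has sum $\geq 2$, then $\varphi(g-1)\geq 1$, so $\varphi$ dominates all three. This proves (2).
\end{proof}

The EO stratification extends to $S^*$. We write $E^*$ for the extension of a stratum $E$, and $Y_d^*$ for the union of the $E^*$ with $\dim E\leq d$. A boundary point has positive toric rank, so it belongs to a stratum of positive $p$-rank. In other words, $E^*=E$ whenever $E\subset V_0$.

\begin{theorem}[{\cite[\S\S1.5, 1.6]{Boxer}; see also \cite{GK}}]\label{th-hasse}
The extended strata $E^*$ are affine. For $1\leq e\leq n$, the set $Y_e^*$ is closed in $S^*$, and some positive power of $\omega$ has a section $h_e$ on $Y_e^*$ whose zero set is $Y_{e-1}^*$.
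\end{theorem}

\subsection{Newton strata and leaves}\label{sec-leaves}
A Newton stratum is the locally closed subset of $S$ where the Newton polygon takes a given value. The \emph{leaf} through $x\in S(k)$ is
\[
C(x)=\{y\in S(k) : A_y[p^\infty]\simeq A_x[p^\infty]\}.
\]
It is a finite disjoint union of Oort's central leaves, whose definition also involves the polarization. Both EO strata and Newton strata are unions of leaves.

\begin{theorem}\label{th-leaves}\
\begin{enumerate}
\item There exists $m\geq 1$ such that $A_y[p^m]\simeq A_x[p^m]$ implies $y\in C(x)$.
\item Each leaf is closed in its Newton stratum and is smooth. If $\nu_1\geq\dots\geq\nu_{2g}$ are the slopes of $A_x$, then $C(x)$ has pure dimension
\[
\sum_{i=1}^g(g+1-i)(2\nu_i-1).
\]
\item The inclusion of a Newton stratum in $S$ is an affine morphism. Hence so is the inclusion of a leaf.
\end{enumerate}
\end{theorem}

Parts (1) and (2) are due to Oort \cite[\S\S1--3]{Oort-fol}. The dimension is the number $2\langle\rho,\nu\rangle$ of \cite[\S2.3]{Hamacher}. Part (3) is \cite[Main Th.~B]{Vasiu}.

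\begin{lemma}\label{lem-leafdim}
A leaf which is not contained in $\Sigma$ has dimension at least $(g+1)/2$.
\end{lemma}

\begin{proof}
Put $x_i=2\nu_i-1$ for $1\leq i\leq g$. These numbers are non-negative, non-increasing and not all zero. The break points of a Newton polygon are integral, so the slopes greater than $1/2$ have integral sum. Hence $\sum x_i$ is a positive integer. Chebyshev's sum inequality gives
\[
\sum_{i=1}^g(g+1-i)x_i\ \geq\ \frac{g+1}{2}\sum_{i=1}^g x_i\ \geq\ \frac{g+1}{2}.\qedhere
\]
\end{proof}

\section{Skeleta as complete intersections}\label{sec-ci}

\subsection{Complete intersections away from the boundary}
We need a variant of the Grothendieck--Lefschetz theorems in which the ambient variety may be singular away from the complete intersection. We deduce it from the case of projective space.

Write $\Vect(X)$ for the category of vector bundles on a scheme or formal scheme $X$. Let $P\subset\PP^n$ be a linear subspace of dimension $\geq 2$ over an algebraically closed field, and let $\widehat{\PP}$ be the formal completion along $P$. By \cite[Chap.~IV, Th.~1.5]{Hartshorne}, completion is an equivalence
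\begin{equation}\label{eq-leff}
\varinjlim_{U\supset P}\Vect(U)\xrightarrow{\ \sim\ }\Vect(\widehat\PP),
\end{equation}
where $U$ runs over the open neighborhoods of $P$.

\begin{proposition}\label{prop-ci}
Let $X$ be an integral projective variety of dimension $n$ over an algebraically closed field, $X^0\subset X$ a smooth open subset and $L$ an ample line bundle. Let $Y$ be the zero scheme of sections $s_1,\dots,s_{n-d}$ of $L$. Assume that $\dim Y=d\geq 2$ and $Y\subset X^0$.
\begin{enumerate}
\item The scheme $Y$ is connected, and $\pi_1(Y)\to\pi_1(X^0)$ is an isomorphism.
\item If $d\geq 3$ and the characteristic is $p>0$, then $\Pic(X^0)[1/p]\to\Pic(Y_{\rm red})[1/p]$ is an isomorphism.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\widehat X$ be the completion of $X$ along $Y$. We first show that completion is an equivalence
\begin{equation}\label{eq-leffX}
\varinjlim_{U\supset Y}\Vect(U)\xrightarrow{\ \sim\ }\Vect(\widehat X).
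\end{equation}
For a suitable $m$, choose sections $t_0,\dots,t_d$ of $L^m$ without common zero on $Y$. The $s_i^m$ and the $t_j$ define a finite surjective morphism $f:X\to\PP^n$. Set-theoretically, $Y$ is the preimage of a linear subspace $P$ of dimension $d$.

Since $f$ is closed, the sets $f^{-1}(U)$ with $U\supset P$ are cofinal among the neighborhoods of $Y$. For small $U$, the scheme $f^{-1}(U)$ is smooth, hence flat over $U$. Thus $f_*$ takes vector bundles near $Y$ to vector bundles near $P$. It also commutes with completion. Applying \eqref{eq-leff} to $f_*\mathscr Hom(F,F')$ shows that \eqref{eq-leffX} is fully faithful.

Let $\mathfrak F$ be a vector bundle on $\widehat X$. Its direct image is a vector bundle on $\widehat\PP$ with an action of the completion of $f_*\Ocal_X$. By \eqref{eq-leff}, the bundle and the action both extend to some $U\supset P$. This gives a coherent sheaf on $f^{-1}(U)$ with completion $\mathfrak F$. It is locally free near $Y$, which proves \eqref{eq-leffX}.

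Every closed subset of $X$ of dimension $\geq n-d$ meets $Y$. So if $Y\subset U\subset X^0$ with $U$ open, then $X^0\setminus U$ has codimension at least $d+1$. Consequently $\Pic(X^0)=\Pic(U)$. By purity of the branch locus, $X^0$ and $U$ also have the same finite \'etale covers.

We now prove (1). Finite \'etale covers of $Y$ are the same as finite \'etale algebras over $\Ocal_{\widehat X}$. The equivalence \eqref{eq-leffX} respects tensor products, and a finite locally free algebra which is \'etale along $Y$ is \'etale near $Y$. Hence restriction from $X^0$ to $Y$ is an equivalence on finite \'etale covers.

For (2), let $I$ be the ideal of $Y$ and let $Y^{(j)}$ be defined by $I^{j+1}$. By the above,
\[
\Pic(X^0)=\Pic(\widehat X)=\varprojlim_j\Pic(Y^{(j)}).
\]
The second equality holds because the finite-dimensional spaces $H^0(Y^{(j)},\Ocal)$ satisfy the Mittag-Leffler condition.

The $s_i$ form a regular sequence along $Y$. Hence $Y$ is Cohen--Macaulay of pure dimension $d$, and $I^j/I^{j+1}$ is a direct sum of copies of $L^{-j}|_Y$. Since $d\geq 3$, Serre duality and Serre vanishing give $H^i(Y,I^j/I^{j+1})=0$ for $i=1,2$ and $j\gg0$. Therefore $\Pic(Y^{(j)})\to\Pic(Y^{(j-1)})$ is bijective for $j\gg 0$, and $\Pic(X^0)=\Pic(Y^{(j)})$ for such $j$.

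Finally, a power of the absolute Frobenius of $Y^{(j)}$ factors through $Y_{\rm red}$. So the kernel and cokernel of $\Pic(Y^{(j)})\to\Pic(Y_{\rm red})$ are killed by a power of $p$.
\end{proof}

\subsection{Application to skeleta}

\begin{lemma}\label{lem-skeleta}\
\begin{enumerate}
\item For $d\leq g-1$, the skeleton $Y_d\subset S$ is the zero set in $S^*$ of $n-d$ sections of a positive power of $\omega$.
\item The set $Y_e^*\cap\partial$ is empty for $e<g$, and has dimension at most $e-g$ for $e\geq g$.
\end{enumerate}
\end{lemma}

\begin{proof}
Replace the sections $h_e$ of Th.~\ref{th-hasse} by powers, so that they have the same weight and extend to $S^*$. This is possible because $\omega$ is ample. By descending induction, the zero set of $h_n,\dots,h_{d+1}$ is $Y_d^*$. For $d\leq g-1$ one has $Y_d^*=Y_d$, by Lem.~\ref{lem-small}(1). This proves (1) and the first half of (2).

If $e\geq g$, the $e-g+1$ sections $h_e,\dots,h_g$ have no common zero on the projective scheme $Y_e^*\cap\partial$. Hence its dimension is at most $e-g$.
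\end{proof}

\begin{corollary}\label{cor-skeleta}
The skeleton $Y_2$ is connected and $\pi_1(Y_2)\simeq\pi_1(S)$. If $g\geq 4$, then $\Pic(S)[1/p]\simeq\Pic(Y_3)[1/p]$.
\end{corollary}

\begin{proof}
Apply Prop.~\ref{prop-ci} to $X=S^*$ and $X^0=S$, using Lem.~\ref{lem-skeleta}(1).
\end{proof}

\section{Vanishing along leaves}\label{sec-vanishing}

\subsection{Leaves as fibers}

\begin{lemma}\label{lem-fibers}
There is a partition $S=T_1\sqcup\dots\sqcup T_r$ into locally closed unions of leaves, together with morphisms $T_j\to B_j$ to varieties, such that:
\begin{enumerate}
\item each $T_1\cup\dots\cup T_j$ is open in $S$;
\item every non-empty fiber of $T_j\to B_j$ over a $k$-point is, as a set, a leaf.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $m$ as in Th.~\ref{th-leaves}(1) and put $b=p^{2gm}$. Let $H$ be the reduced affine scheme of finite type which parametrizes commutative Hopf algebra structures on $k^b$. The orbits of $\GL_b$ on $H(k)$ are the isomorphism classes of finite $k$-group schemes of order $b$.

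By Rosenlicht's theorem \cite{Rosenlicht}, every non-empty $\GL_b$-stable closed subset of $H$ has a non-empty stable open subset admitting a geometric quotient. Noetherian induction gives a stable partition $H=H_1\sqcup\dots\sqcup H_r$, with each $H_1\cup\dots\cup H_j$ open, and morphisms $H_j\to B_j$ whose fibers are the orbits.

Let $\widetilde S\to S$ be the frame bundle of the locally free $\Ocal_S$-module underlying $\Ocal_{A[p^m]}$. The structure constants define an equivariant morphism $\widetilde S\to H$. The preimage of $H_j$ descends to a subset $T_j\subset S$, and its invariant morphism to $B_j$ descends to $T_j$. Property (2) holds by the choice of $m$.
\end{proof}

\subsection{The vanishing theorem}
Recall that if $V$ is smooth and affine of pure dimension $e$ over $k$, then
\begin{equation}\label{eq-artin}
H^i_c(V,\Lambda)=0\quad\text{for } i<e.
\end{equation}
This is Artin's vanishing theorem combined with Poincar\'e duality \cite[Exp.~XIV, XVIII]{SGA4}.

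\begin{proposition}\label{prop-vanish}
Let $E$ be an EO stratum and $U\subset E$ an open union of leaves, all of dimension $>d$. Let $V\to E$ be an \'etale morphism with $V$ affine. Then
\[
H^i_c(V\times_EU,\Lambda)=0\quad\text{for } i\leq d.
\]
\end{proposition}

\begin{proof}
Let $V_j$ be the preimage in $V$ of $U\cap T_j$. By Lem.~\ref{lem-fibers}(1) and the excision sequence, it suffices to prove the vanishing for each $V_j$.

Consider the morphism $f:V_j\to B_j$. Since $U$ is a union of leaves, a non-empty fiber of $f$ over a $k$-point is, up to nilpotents, of the form $V\times_EC=V\times_SC$ for a leaf $C\subset U$. This scheme is \'etale over $C$, hence smooth of pure dimension $>d$. It is affine over $V$ by Th.~\ref{th-leaves}(3), hence affine.

By \eqref{eq-artin} and proper base change, the constructible sheaf $R^if_!\Lambda$ has zero stalks at all closed points for $i\leq d$. It therefore vanishes, and the Leray spectral sequence gives the result.
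\end{proof}

\subsection{Admissible subsets}

\begin{definition}
Let $d\geq 1$. A closed subset $Z\subset V_0$ is \emph{$d$-admissible} if:
\begin{enumerate}
\item $Z$ is a union of leaves and contains $Y_d$;
\item for every EO stratum $E$ which meets $Z$, all leaves in $E\setminus Z$ have dimension $>d$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem-adm}
A closed subset $Z\subset V_0$ is $d$-admissible in each of the following cases:
\begin{enumerate}
\item $Z$ is a union of EO strata and contains $Y_d$.
\item $Z$ is a union of leaves, $Z$ contains $\Sigma$, and $g\geq 2d$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (1), a stratum which meets $Z$ is contained in $Z$. In case (2), Lem.~\ref{lem-leafdim} shows that every leaf outside $Z$ has dimension $>d$. In particular, no such leaf lies in $Y_d$, so $Y_d\subset Z$.
\end{proof}

The next result concerns arbitrary covers of $Z$, which are not assumed to extend to $S$.

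\begin{theorem}\label{th-restrict}
Let $Z$ be $d$-admissible, let $Z'\to Z$ be finite \'etale, and let $Y'\subset Z'$ be the preimage of $Y_d$. Then
\[
H^i(Z',\Lambda)\longrightarrow H^i(Y',\Lambda)
\]
is bijective for $i\leq d-2$ and injective for $i=d-1$.
\end{theorem}

\begin{proof}
The scheme $Z'$ is proper. So it suffices to show that $H^i_c(Z'\setminus Y',\Lambda)=0$ for $i\leq d-1$. For an EO stratum $E$, let $Z'_E\subset Z'$ be the preimage of $Z\cap E$. Filtering by skeleta, we reduce to proving
\begin{equation}\label{eq-ZE}
H^i_c(Z'_E,\Lambda)=0\quad\text{for } i\leq d-1,
\end{equation}
for each stratum $E$ of dimension $>d$ which meets $Z$.

Such a stratum lies in $V_0$, so $E=E^*$ is affine by Th.~\ref{th-hasse}. An \'etale algebra over a quotient of a ring lifts to an \'etale algebra over the ring itself \cite[Tag 04D1]{Stacks}. Hence there is an \'etale morphism $V\to E$, with $V$ affine, such that $V\times_E(Z\cap E)\simeq Z'_E$. It need not be finite.

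Put $U=E\setminus Z$. We have an exact sequence
\[
H^i_c(V,\Lambda)\longrightarrow H^i_c(Z'_E,\Lambda)\longrightarrow H^{i+1}_c(V\times_EU,\Lambda).
\]
Let $i\leq d-1$. The left term vanishes by \eqref{eq-artin}, because $V$ is smooth and affine of pure dimension $\dim E>d$. The right term vanishes by Prop.~\ref{prop-vanish}. This proves \eqref{eq-ZE}.
\end{proof}

\section{Fundamental groups of strata}\label{sec-pi1}

\subsection{Unions of Ekedahl--Oort strata}
For unions of EO strata, we can dispense with completeness. We use Grothendieck's connectedness theorem \cite[Exp.~XIII, \S2]{SGA2} in the following form. Let $X$ be an irreducible projective variety of dimension $e\geq 3$, and $H\subset X$ the zero set of a non-zero section of an ample line bundle. Then $H\setminus B$ is non-empty and connected for every closed subset $B\subset H$ of dimension $<e-2$.

\begin{proposition}\label{prop-EO}
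Let $Z\subset S$ be a closed union of EO strata containing $Y_2$, and let $Z'\to Z$ be finite \'etale. Write $Z'_e\subset Z'$ for the preimage of $Y_e$. Then $\pi_0(Z'_2)\to\pi_0(Z')$ is bijective.
\end{proposition}

\begin{proof}
We show that $\pi_0(Z'_{e-1})\to\pi_0(Z'_e)$ is bijective for every $e\geq 3$. The open set $Z'_e\setminus Z'_{e-1}$ is smooth of pure dimension $e$, or empty. Let $T$ be one of its connected components and $\overline T$ the closure of $T$ in $Z'$. The closed sets $\overline T$ are irreducible, cover $Z'_e$ together with $Z'_{e-1}$, and meet one another only inside $Z'_{e-1}$. It therefore suffices to prove that $\overline T\cap Z'_{e-1}$ is non-empty and connected.

Take the closure in $S^*$ of the image of $T$, and let $X$ be its normalization in the function field of $T$. Then $X$ is irreducible and projective of dimension $e$, with a finite morphism $f:X\to Y_e^*$. Since $\overline T\to S$ is finite, $f^{-1}(S)$ is the normalization of $\overline T$.

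Let $H=f^{-1}(Y_{e-1}^*)$ be the zero set of $f^*h_e$, and put $B=H\cap f^{-1}(\partial)$. By Lem.~\ref{lem-skeleta}(2), the set $B$ is empty or has dimension at most $e-1-g<e-2$. Hence $H\setminus B$ is non-empty and connected. It surjects onto $\overline T\cap Z'_{e-1}$, which proves the claim.
\end{proof}

\subsection{The ambient variety}
To identify $\pi_1(S)$, we lift a complete surface in $S$ to characteristic zero. This avoids any discussion of wild ramification along the boundary. We use two standard facts, valid for $g\geq 3$ and every prime $q$: the group $\Sp_{2g}(\ZZ_q)$ has no non-trivial continuous abelian quotient, and every proper normal subgroup of $\Sp_{2g}(\FF_q)$ is central.

\begin{proposition}\label{prop-ambient}
The representation $\rho_S:\pi_1(S)\to\Gamma^p$ is an isomorphism.
\end{proposition}

\begin{proof}
The boundary $\partial$ has codimension $g\geq 3$. By Bertini's theorem, $n-2$ general sections of a large power of $\omega$ cut out in $S^*$ a smooth connected surface $Y\subset S$ which meets the ordinary locus. Lift these sections to $\Sscr^*$. Their zero scheme $\Yscr$ is proper over $W$ and has special fiber $Y$. Hence it lies in $\Sscr$, and it is smooth over $W$ by the Jacobian criterion.

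Let $K$ be an algebraic closure of the fraction field of $W$, and $R\subset K$ its valuation ring. By Prop.~\ref{prop-ci}(1),
\[
\pi_1(Y)\simeq\pi_1(S)\qquad\text{and}\qquad\pi_1(\Yscr_K)\simeq\pi_1(\Sscr_K).
\]
The second group is the profinite completion of the principal congruence subgroup $\Gamma(N)\subset\Sp_{2g}(\ZZ)$. By the congruence subgroup theorem \cite{BMS}, its action on the full Tate module identifies it with
\[
\widehat\Gamma:=\Gamma^p\times\Sp_{2g}(\ZZ_p).
\]
Consider the specialization map
\[
{\rm sp}:\widehat\Gamma=\pi_1(\Yscr_K)\longrightarrow\pi_1(\Yscr_R)=\pi_1(Y).
\]
It is surjective \cite[Exp.~X]{SGA1}. The prime-to-$p$ torsion of $A$ is \'etale over $\Yscr_R$, so $\rho_Y\circ{\rm sp}$ is the projection onto $\Gamma^p$. Hence $M:=\ker({\rm sp})$ is a closed normal subgroup of $\Sp_{2g}(\ZZ_p)$. It remains to show that $M=\Sp_{2g}(\ZZ_p)$.

Let $O$ be the henselization of the local ring of $\Yscr_R$ at the generic point of $Y$. It is a normal domain; let $F$ be its fraction field. Both maps in
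\[
\Gal(\overline F/F)\longrightarrow\pi_1(\Spec O)=\pi_1(\Spec k(Y))\longrightarrow\pi_1(Y)
\]
are surjective, because $O$ and $Y$ are normal. Thus the image $D$ of $\Gal(\overline F/F)$ in $\widehat\Gamma$ satisfies $DM=\widehat\Gamma$.

The generic point of $Y$ is ordinary, so the identity component of $A[p]$ over $O$ is finite flat of order $p^g$. Therefore $D$ stabilizes a $g$-dimensional subspace of $A[p](\overline F)\simeq\FF_p^{2g}$. If the image of $M$ in $\Sp_{2g}(\FF_p)$ were central, all of $\Sp_{2g}(\FF_p)$ would stabilize this subspace, which is absurd. So $M$ surjects onto $\Sp_{2g}(\FF_p)$. It follows that $\Sp_{2g}(\ZZ_p)/M$ is a pro-$p$ group. It has no non-trivial abelian quotient, so it is trivial.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{th-main}
Let $Z\subset S$ be either a closed union of EO strata with $\dim Z\geq 2$, or a $2$-admissible subset. Then $Z$ is connected, and the maps
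\[
\pi_1(Y_2)\longrightarrow\pi_1(Z)\longrightarrow\pi_1(S)\longrightarrow\Gamma^p
\]
are isomorphisms.
\end{theorem}

By Lem.~\ref{lem-adm}(2), this contains Th.~\ref{th-intro-pi1}.

\begin{proof}
In both cases $Y_2\subset Z$, by Lem.~\ref{lem-small}(2) or by definition. Let $Z'\to Z$ be finite \'etale and let $Y'$ be the preimage of $Y_2$. Then $\pi_0(Y')\to\pi_0(Z')$ is bijective. This is Prop.~\ref{prop-EO} in the first case, and Th.~\ref{th-restrict} with $d=2$, $i=0$ in the second.

Since $Y_2$ is connected, it follows that $Z$ is connected and that $\pi_1(Y_2)\to\pi_1(Z)$ is surjective. The composite $\pi_1(Y_2)\to\pi_1(S)$ is an isomorphism by Cor.~\ref{cor-skeleta}. Hence the first two maps are isomorphisms. The third is an isomorphism by Prop.~\ref{prop-ambient}.
\end{proof}

\begin{corollary}\label{cor-coarse}
For $Z$ as in Th.~\ref{th-main}, the image $Z_1$ of $Z$ in the coarse moduli space of principally polarized abelian varieties is simply connected.
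\end{corollary}

\begin{proof}
The group $G=\Sp_{2g}(\ZZ/N)$ acts on $S$ and preserves $Z$. The fundamental group of the stack $[Z/G]$ is an extension of $G$ by $\pi_1(Z)$. By Th.~\ref{th-main}, monodromy identifies it with $\Sp_{2g}(\widehat\ZZ^p)$.

The map $[Z/G]\to Z_1$ is a universal homeomorphism. So a connected Galois cover of $Z_1$ gives a finite quotient $Q$ of $\Sp_{2g}(\widehat\ZZ^p)$, in which the automorphism group of every point of $[Z/G]$ has trivial image.

Suppose $Q\neq 1$. Then $Q$ has a simple quotient. By the facts recalled before Prop.~\ref{prop-ambient}, this quotient is $\PSp_{2g}(\FF_\ell)$ for some $\ell\neq p$, with the map given by reduction modulo $\ell$. Now $Z$ contains $Y_0$, hence the $g$-th power of a supersingular elliptic curve with its product polarization. The automorphism exchanging two factors is not a scalar modulo $\ell$. This is a contradiction.
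\end{proof}

\subsection{Counter-examples}\label{sec-counter}
The group $\Gamma^p$ is infinite and has finite abelianization. We use this to explain why the bounds in Th.~\ref{th-intro-pi1} are needed.

First let $Z=Y_1$. Its irreducible components are rational curves \cite{Oort-strat}. Hence $\pi_1(Z)$ is a free profinite group, and it cannot be isomorphic to $\Gamma^p$.

Next let $g=3$ and $Z=\Sigma$. By the uniformization theorem of Rapoport--Zink \cite[Chap.~6]{RZ}, a connected component of $\Sigma$ has the form $\Delta\backslash\mathcal M$. Here $\mathcal M$ is a connected scheme over which the prime-to-$p$ Tate module is constant. The group $\Delta$ is torsion-free, acts freely on $\mathcal M$, and acts properly on the building of a $p$-adic group of semisimple rank $\lfloor g/2\rfloor=1$. This building is a tree, so $\Delta$ is free. If $\Delta$ is trivial, then so is the monodromy. Otherwise the fundamental group surjects onto $\widehat\ZZ$. In neither case is $\rho_\Sigma$ an isomorphism.

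\section{Picard groups of complete strata}\label{sec-pic}

\subsection{Restriction of line bundles}
Recall that a numerically trivial line bundle on a projective scheme over $k=\overline\FF_p$ is torsion. Indeed, such line bundles are the $k$-points of a group scheme of finite type \cite[Exp.~XIII]{SGA6}.

\begin{theorem}\label{th-pic}
Let $g\geq 4$ and let $Z$ be $3$-admissible. Then restriction induces an isomorphism
\[
\Pic(S)[1/p]\xrightarrow{\ \sim\ }\Pic(Z)[1/p],
\]
and $\Pic(Z)\otimes\QQ=\QQ\,\omega$.
\end{theorem}

By Lem.~\ref{lem-adm}, this contains Th.~\ref{th-intro-pic}.

\begin{proof}
By Cor.~\ref{cor-skeleta}, the composite
\[
\Pic(S)[1/p]\longrightarrow\Pic(Z)[1/p]\longrightarrow\Pic(Y_3)[1/p]
\]
is an isomorphism. For the first assertion, it therefore suffices to show that a line bundle $L$ on $Z$ which is trivial on $Y_3$ has $p$-power order.

Let $\ell\neq p$. By Th.~\ref{th-restrict}, the map $H^i(Z,\mu_{\ell^a})\to H^i(Y_3,\mu_{\ell^a})$ is injective for $i\leq 2$ and all $a$. Taking $i=2$, we find that the first Chern class of $L$ vanishes modulo $\ell^a$ for all $a$. Hence $L$ has degree zero on every curve in $Z$, and so $L$ is torsion.

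The schemes $Z$ and $Y_3$ are proper and reduced. The Kummer sequence thus identifies the $\ell$-torsion of their Picard groups with $H^1(-,\mu_\ell)$. Taking $i=1$, we find that the kernel of $\Pic(Z)\to\Pic(Y_3)$ has no $\ell$-torsion. As this holds for all $\ell\neq p$, the order of $L$ is a power of $p$.

It remains to check that $\Pic(S)\otimes\QQ=\QQ\,\omega$. The toroidal compactification of \S\ref{sec-siegel} gives a specialization isomorphism
\[
H^2(S,\QQ_\ell)\simeq H^2(\Gamma(N),\QQ)\otimes\QQ_\ell .
\]
For $g\geq 4$, this space has dimension one by Borel's stability theorem \cite{Borel}; see \cite{Tshishiku} for the explicit range. It is spanned by $c_1(\omega)$, since $\omega$ has positive degree on the complete curves in $Y_3$.

Let $L\in\Pic(S)$ and write $c_1(L)=t\,c_1(\omega)$. Taking degrees on one such curve shows that $t=u/v$ with $u,v\in\ZZ$ and $v>0$. The bundle $L^v\otimes\omega^{-u}$ is then numerically trivial on $Y_3$, hence torsion on $Y_3$. By Cor.~\ref{cor-skeleta}, it is torsion on $S$.
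\end{proof}

\subsection{Morphisms from complete strata}

\begin{corollary}\label{cor-finite}
Let $Z$ be as in Th.~\ref{th-pic}; for instance $Z=V_0$ with $g\geq 4$, or $Z=\Sigma$ with $g\geq 6$. Then every morphism $f$ from $Z$ to a projective variety is constant or finite.
\end{corollary}

\begin{proof}
Let $L$ be an ample line bundle on the target. By Th.~\ref{th-pic}, one has $f^*L=t\,\omega$ in $\Pic(Z)\otimes\QQ$ for some $t\in\QQ$. Since $f^*L$ is nef, $t\geq 0$. If $t>0$, then $f^*L$ is ample and $f$ is finite. If $t=0$, then $f$ contracts every curve. A $3$-admissible subset is $2$-admissible, so $Z$ is connected by Th.~\ref{th-main}, and $f$ is constant.
\end{proof}

\end{document}
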